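\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\def\O{\mathcal{O}}
\def\C{\mathbb{C}}
\def\ch{\mathrm{ch}}
\def\Sing{\mathrm{Sing}\,}
\def\dv{\mathrm{div}\,}
\def\ta{\tilde\alpha}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newenvironment{pf}[1][Proof]{\par\noindent{\it #1.} }{ QED.\par\medskip}
\begin{document}

\centerline{\LARGE Cohomologies of Affine Abelian Varieties}
\bigskip
\centerline{\LARGE and the Hyper-elliptic Schottky Problem.}
\vskip 1.5cm

\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract.}
Let $D$ be a reduced ample divisor on an Abelian variety $J$ of dimension $g$. We prove that the highest cohomology group of $J-D$ comes from $J$ exactly when $(J,D)$ is a product of hyper-elliptic Jacobians with its theta divisor. This gives the characterization of hyper-elliptic Jacobians conjectured by Nakayashiki and Smirnov. We then show that a gap separates the hyper-elliptic case from the others. For every other irreducible theta divisor $\Theta$, the step $F^{g-1}$ of the Hodge filtration of $H^g(J-\Theta)$ has dimension $2^g$ or $2^g-1$ instead of $1+g(g+1)/2$, and the minimal exponent of $\Theta$ is at least $2g/(g+1)$ instead of $3/2$.

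\section{Introduction.}

For an algebraically integrable system, a generic complex level of the integrals of motion typically has the form $J-D$. Here $J$ is an Abelian variety of dimension $g$, $D$ is an ample divisor, and the commuting flows are the invariant vector fields $\partial_1,\dots,\partial_g$ on $J$. Observables restrict to the affine ring $A$ of $J-D$. By the algebraic de Rham theorem, observables modulo time derivatives form the highest cohomology group:
$$
A/\textstyle\sum_i\partial_iA\simeq H^g(J-D).
$$
All varieties and cohomology groups in this paper are taken over $\C$.

Nakayashiki and Smirnov \cite{NS} used this group to describe the observables of the Mumford system, where $J$ is a hyper-elliptic Jacobian and $D$ is its theta divisor. For any principally polarized $(J,\Theta)$, let $\omega\in H^2(J)$ be the class of $\Theta$. Restriction induces a map
\begin{equation}
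W^g:=H^g(J)/\omega\wedge H^{g-2}(J)\longrightarrow H^g(J-\Theta).\label{W}
\end{equation}
They conjectured that it is bijective for hyper-elliptic Jacobians, and Nakayashiki proved this in \cite{N}. They also showed that it is not onto if $\Theta$ is non-singular and $g\ge3$. This led them, at the end of section 6 of \cite{NS}, to the converse conjecture: bijectivity of (\ref{W}) should distinguish hyper-elliptic Jacobians.

Our first result proves this conjecture, and allows an arbitrary ample divisor. Curves of genus $1$ and $2$ are counted as hyper-elliptic.

\begin{theorem}\label{T1}
Let $D$ be a reduced ample divisor on $J$. The restriction $r:H^g(J)\to H^g(J-D)$ is surjective if and only if $(J,D)$ is a product of hyper-elliptic Jacobians and $D$ is a theta divisor of the product polarization. For a principally polarized $(J,\Theta)$, the map (\ref{W}) is bijective if and only if $(J,\Theta)$ is a hyper-elliptic Jacobian.
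\end{theorem}

The obstruction lies in the second step of the Hodge filtration, which is represented by forms with double poles. We determine the possible dimensions of this step.

\begin{theorem}\label{T2}
Let $\Theta$ be irreducible. Then
$$
\dim F^{g-1}H^g(J-\Theta)=
\begin{cases}
1+\frac12g(g+1)&\text{if $(J,\Theta)$ is a hyper-elliptic Jacobian,}\\
2^g\ \text{ or }\ 2^g-1&\text{otherwise.}
\end{cases}
$$
In the second case the cokernel of (\ref{W}) is non-zero and has dimension at least $2^g-2-\frac12g(g+1)$.
\end{theorem}

There is a corresponding gap in the singularities of $\Theta$. The minimal exponent $\ta$ of a divisor is minus the largest root of $b(s)/(s+1)$, where $b$ is its Bernstein--Sato polynomial. It is $\infty$ for a smooth divisor, and smaller values mean worse singularities. The theorem of Ein and Lazarsfeld \cite{EL} says that $\ta(\Theta)>1$ if $\Theta$ is irreducible. Schnell and Yang \cite{SY} found $\ta(\Theta)=3/2$ for hyper-elliptic Jacobians with $g\ge3$.

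\begin{theorem}\label{T3}
If $\Theta$ is irreducible and $(J,\Theta)$ is not a hyper-elliptic Jacobian, then
$$
\ta(\Theta)\ge\frac{2g}{g+1},
$$
and the minimal exponent is at least $2$ outside at most one point. Consequently $\ta(\Theta)\ge3/2$ for every irreducible theta divisor, with equality exactly for hyper-elliptic Jacobians with $g\ge3$.
\end{theorem}

The bound is attained by the intermediate Jacobian of a smooth cubic threefold. There $g=5$ and the only singularity is an ordinary triple point \cite{Be}, so $\ta=5/3$. We do not classify the varieties which have the exceptional point.

Let us explain the relation to earlier work. We study the zero scheme $Z$ of the first Hodge ideal of $\Theta$, as was first done by Musta\c t\u a and Popa \cite{MP}. Recently Meng and Popa \cite{MeP} and Huang and Jiang \cite{HJ} proved that such a scheme is a generic vanishing subvariety in the sense of \cite{PP}. Using a classification due to Chen \cite{Ch}, they settled the case $\dim Z=g-3$, which is Beauville's conjecture. Thus Propositions \ref{P2} and \ref{P3} below are not new, although we include short proofs. Theorem \ref{T1} needs only these two propositions and the results of section 2.

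Theorems \ref{T2} and \ref{T3} require two new results. Proposition \ref{P4} excludes $0<\dim Z<g-3$. In \cite{MeP} this is derived from the generic vanishing conjecture of \cite{PP}; our proof is unconditional. Proposition \ref{P5} is a local inequality for hypersurfaces, which treats the case $\dim Z=0$.

The rest of the paper has five sections and two appendices.

In section 2 we express $F^{g-1}H^g(J-\Theta)$ through the ideal of $Z$. In section 3 we state the decomposition $\Theta=Z+V$ and the Chern characters of its summands.

In section 4 we show that $\dim Z=g-3$ forces the theta function to solve the KP equation. In section 5 we compare the ramification of the sum and difference maps $Z\times V\to\Theta$, and find that no other positive dimension occurs.

The theorems are proved in section 6. The appendices contain the proofs of Propositions \ref{P2} and \ref{P5}.

\section{Affine Abelian varieties and their Hodge filtration.}

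Let $D\subset J$ be reduced and ample. The sheaf $\O(*D)$ carries Saito's Hodge filtration
$$
F_k=I_k\otimes\O((k+1)D),\qquad \partial_iF_k\subset F_{k+1},\qquad k\ge0 .
$$
The Hodge ideals $I_k$ depend only on the pair $(J,D)$ and are trivial outside $\Sing D$. The ideal $I_0$ is the multiplier ideal of $(1-\epsilon)D$. We use three facts from \cite{MP} (section 7, Theorem 28.2 and Theorem E).
\begin{description}
\item[(a)] $F^{g-k}H^g(J-D)$ is the $g$-th hypercohomology group of the complex $\Omega^{g-k}\otimes F_0\to\cdots\to\Omega^g\otimes F_k$, placed in degrees $g-k,\dots,g$.
\item[(b)] $H^i(J,F_k\otimes P)=0$ for $i>0$ and $P\in\mathrm{Pic}^0(J)$.
\item[(c)] $I_1$ vanishes on every subvariety of $\Sing D$ of dimension $g-3$.
\end{description}
Since $r$ is a morphism of mixed Hodge structures, we also have
\begin{equation}
\mathrm{Im}(r)\cap F^pH^g(J-D)=r(F^pH^g(J)).\label{strict}
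\end{equation}

\begin{lemma}\label{L1}
If $r$ is surjective, then $D$ defines a principal polarization.
\end{lemma}
\begin{pf}
By (a) and (\ref{strict}), $h^0(F_0)\le1$. Equality holds because $F_0$ contains the constants. By (b) the Fourier--Mukai transform of $F_0$ is a line bundle. Its Euler characteristic is $\pm\,\mathrm{rank}\,F_0=\pm1$, so it is non-degenerate and its inverse transform is locally free \cite[Ch.~14]{BL}. Hence $I_0$ is invertible. Being trivial in codimension one, it is trivial, and $h^0(\O(D))=1$.
\end{pf}

Now let $D=\Theta$ be the zero divisor of the Riemann theta function $\theta$, so that $\Theta=-\Theta$. By a theorem of Koll\'ar, $I_0=\O$. If $\Theta$ is irreducible, it is normal and has rational singularities (see \cite{EL} for both results). In that case the Gauss map $x\mapsto[d\theta(x)]$ from $\Theta$ to $\mathbb{P}^{g-1}$ is dominant \cite[4.4]{BL}.

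\begin{prop}\label{P1}
{\rm(1)} $F^{g-1}H^g(J-\Theta)\simeq H^0(J,I_1(2\Theta))$.

\noindent{\rm(2)} The intersection of this space with $\mathrm{Im}(r)$ has dimension at most $1+\frac12g(g+1)$.

\noindent{\rm(3)} The second order theta functions
\begin{equation}
\theta^2,\qquad \theta\,\partial_i\partial_j\theta-\partial_i\theta\,\partial_j\theta\quad(i\le j)\label{wp}
\end{equation}
lie in $H^0(J,I_1(2\Theta))$. They are linearly independent if $\Theta$ is irreducible.
\end{prop}
\begin{pf}
The sheaf $\Omega^{g-1}(\Theta)$ has no higher cohomology, and its global sections are constant forms, which are closed. So (1) follows from (a). Statement (2) follows from (\ref{strict}), since $\dim F^{g-1}W^g=1+g^2-\binom g2$.

Locally $\partial_j\log\theta\in F_0$, so $\partial_i\partial_j\log\theta\in F_1$. This gives the first part of (3). A non-trivial linear relation among the functions (\ref{wp}), restricted to $\Theta$, would give a quadric containing the image of the Gauss map.
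\end{pf}

\section{The first Hodge ideal and its theta dual.}

In sections 3--5 we assume that $\Theta$ is irreducible and that the scheme $Z$ defined by $I_1$ is not empty. It is supported in $\Sing\Theta$. Put
$$
d=\dim Z\le g-3,\qquad e=g-1-d\ge2 .
$$
The theta dual of $Z$ is the closed set
$$
V=\{a\in J\ |\ \theta(x+a)\text{ vanishes on the scheme }Z\},
$$
which we give the reduced structure. The symmetry of $\Theta$ implies
\begin{equation}
Z=-Z,\qquad V=-V.\label{sym}
\end{equation}

Let $w_k=\omega^{g-k}/(g-k)!$ be the minimal class of dimension $k$, and let $*$ be the Pontryagin product. We have \cite[16.5]{BL}
\begin{equation}
w_k*w_l=\binom{k+l}{k}w_{k+l},\qquad \omega\, w_k=(g-k+1)\,w_{k-1}.\label{pont}
\end{equation}

\begin{prop}\label{P2}
The schemes $Z$ and $V$ are reduced and irreducible, $\dim V=e$, and $Z+V=\Theta$. Their Chern characters are given by
$$
\ch(\O_Z(\Theta))=w_0+\cdots+w_d,\qquad \ch(\O_V(\Theta))=w_0+\cdots+w_e .
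$$
\end{prop}

This is a combination of the results of \cite{MeP,HJ} with those of \cite{PP,Sch,JP}. A proof is given in Appendix A. It implies $\ch(I_1(\Theta))=w_{d+1}+\cdots+w_g$. By (b) and the Riemann--Roch theorem,
\begin{equation}
h^0(J,I_1(2\Theta))=\binom g0+\binom g1+\cdots+\binom ge .\label{h0}
\end{equation}

\section{Codimension three and the KP equation.}

Let $T=\C^g$ be the tangent space of $J$. An element $q$ of the symmetric algebra of $T$ is both a polynomial on $T^*$ and a differential operator. Its Hirota derivative is
$$
\langle q\rangle(x)=q(\partial_a)\big[\theta(x+a)\theta(x-a)\big]_{a=0}.
$$
The functions (\ref{wp}) span the space of all $\langle c+q\rangle$ with $c$ constant and $q$ quadratic. Shiota's theorem \cite{Sh} states that $(J,\Theta)$ is a Jacobian if $\Theta$ is irreducible and
\begin{equation}
\langle u^4+3v^2-4uv'+c\rangle=0\label{KP}
\end{equation}
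for some $u,v,v'\in T$ and $c\in\C$ with $u\ne0$.

\begin{prop}\label{P3}
If $d=g-3$, then $(J,\Theta)$ is a hyper-elliptic Jacobian.
\end{prop}
\begin{pf}
Here $e=2$, so by (\ref{h0}) the functions (\ref{wp}) form a basis of $H^0(I_1(2\Theta))$. If $a\in\C^g$ lies over $V$, the product $\theta(x+a)\theta(x-a)$ belongs to this space. Hence
\begin{equation}
\theta(x+a)\theta(x-a)=\langle c_a+q_a\rangle(x),\label{add}
\end{equation}
where the constant $c_a$ and the quadratic form $q_a$ depend continuously on $a$.

We first show that $\mathrm{rank}\,q_a\le2$. The same use of the Gauss map appears in \cite[\S4]{GS}. On $\Theta$ the right hand side of (\ref{add}) equals $-2q_a(d\theta(x))$. The left hand side vanishes to second order at the points of $Z+a$, because $Z\subset\Sing\Theta$. Since $Z+V=\Theta$, for general $a\in V$ the Gauss map is \'etale at a general point of $Z+a$. It therefore maps a dense part of $Z+a$ onto a $(g-3)$-dimensional subset of $\mathbb{P}(\mathrm{Ker}\,q_a)$. So the rank is at most $2$ for general $a$, and then for all $a\in V$.

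The surface $V$ contains $0$. Choose an arc $a(t)=t^ku(t)$ in it, with $k\ge1$ and $u=u(0)\ne0$. Compare (\ref{add}) with the Taylor series $\langle1+a^2/2+a^4/24+\cdots\rangle$. Since the functions (\ref{wp}) are independent, the quadratic forms
$$
p_t=24\,t^{-4k}q_{a(t)}-12\,t^{-2k}u(t)^2
$$
have a limit $p$ as $t\to0$, and $\langle u^4-p+c\rangle=0$ for some constant $c$.

Suppose that $p$ is non-degenerate on the span of two vectors $\xi_1,\xi_2\in u^\perp$. Deform them to vectors in $u(t)^\perp$, and add a vector $\xi_0$ with $u(\xi_0)=1$. The Gram determinant of $p_t+12t^{-2k}u(t)^2$ on these three vectors is
$$
12\,t^{-2k}\det\big(p(\xi_i,\xi_j)\big)_{i,j=1,2}+o(t^{-2k}),
$$
which contradicts $\mathrm{rank}\,q_{a(t)}\le2$. Thus $p$ has rank at most one on $u^\perp$, that is, $p=4uv'-3v^2$ for some $v,v'$. This is (\ref{KP}), so $(J,\Theta)$ is a Jacobian. Since $\dim\Sing\Theta\ge g-3$, the curve is hyper-elliptic by Martens' theorem \cite[Ch.~IV]{ACGH}.
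\end{pf}

\section{The sum and difference maps.}

\begin{prop}\label{P4}
If $d\ge1$, then $d=g-3$.
\end{prop}

Assume $d\ge1$. Let $\tilde Z$ and $\tilde V$ be resolutions of $Z$ and $V$, and put $Y=\tilde Z\times\tilde V$. By (\ref{sym}) both maps
$$
f_\pm:Y\longrightarrow J,\qquad f_\pm(z,v)=z\pm v,
$$
have image $\Theta$. They are generically finite, as $\dim Y=g-1$. The divisor $\Theta$ is Gorenstein with rational singularities, so its singularities are canonical. The pull-back of a local generator of $K_\Theta=\O_\Theta(\Theta)$ is therefore holomorphic on $Y$, and we obtain effective divisors $R_\pm$ with
$$
K_Y=f_\pm^*\Theta+R_\pm .
$$
Over the smooth part of $\Theta$, the divisor $R_\pm$ is the ramification divisor of $f_\pm$.

\begin{lemma}\label{L2}
The cycle $f_{+*}R_-$ is zero, and the cycle $f_{+*}R_+$ is not.
\end{lemma}
\begin{pf}
We compute in the cohomology of $J$. Put $n=d+e$, $N=\binom nd$ and $w=w_{g-2}$. By (\ref{pont}),
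$$
w_d*w_e=N\omega,\qquad w_{d-1}*w_e=\frac{Nd}{n}\,w,\qquad w_d*w_{e-1}=\frac{Ne}{n}\,w .
$$
Proposition \ref{P2} gives $\ch(\O_Z)=w_d-(e+1)w_{d-1}+\cdots$. For the map $\nu:\tilde Z\to J$, the Grothendieck--Riemann--Roch theorem gives $\ch(R\nu_*\O)=w_d-\frac12\nu_*K_{\tilde Z}+\cdots$. The higher direct images are supported in dimension at most $d-2$. Hence
$$
\nu_*K_{\tilde Z}=2(e+1)w_{d-1}-2\delta,
$$
where $\delta$ is the effective $(d-1)$-cycle of the sheaf $\nu_*\O/\O_Z$. The same holds for $V$ with $d$ and $e$ exchanged. Adding the two contributions, we find
\begin{equation}
f_{+*}K_Y=\frac{2N}{n}\big(d(e+1)+e(d+1)\big)w-\varepsilon=\Big(2N+\frac{4Nde}{n}\Big)w-\varepsilon,\label{K}
\end{equation}
where $\varepsilon$ is the class of an effective cycle.

Next, $f_{+*}f_+^*\omega=N\omega^2=2Nw$. If $p_1,p_2:Y\to J$ are the maps $z$ and $v$, then $f_+^*\omega+f_-^*\omega=2p_1^*\omega+2p_2^*\omega$. With (\ref{pont}) this gives
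\begin{equation}
f_{+*}f_-^*\omega=\frac{2N}{n}\big(d(e+2)+e(d+2)\big)w-2Nw=\Big(2N+\frac{4Nde}{n}\Big)w .\label{om}
\end{equation}
By (\ref{K}) and (\ref{om}) the class $f_{+*}R_-+\varepsilon$ vanishes. Both terms are effective, so both are zero. Then $f_{+*}R_+=(4Nde/n)\,w\ne0$.
\end{pf}

\begin{pf}[Proof of Proposition \ref{P4}]
By Lemma \ref{L2} there is a component $R$ of $R_+$ with $\dim f_+(R)=g-2$, and $R$ is not a component of $R_-$. Let $y$ be a general point of $R$. Since $\Theta$ is normal, it is smooth at $f_+(y)$. So $f_+$ is ramified at $y$, and its differential has rank exactly $g-2$.

The differentials of $f_+$ and $f_-$ at $y$ have the same image in $T$, namely the sum of the images of $dp_1$ and $dp_2$. Thus $df_-$ also has rank $g-2$ at $y$. If $\Theta$ were smooth at $f_-(y)$, then $R$ would be a component of $R_-$. Hence $f_-(R)\subset\Sing\Theta$.

On the hyperplane $T_yR$ the rank of $df_-$ is at least $g-3$. Therefore $\dim f_-(R)\ge g-3$, and (c) gives $d=g-3$.
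\end{pf}

\section{Characterization of hyper-elliptic Jacobians.}

Propositions \ref{P2}, \ref{P3} and \ref{P4} combine to the following statement.

\begin{cor}\label{C1}
If $\Theta$ is irreducible and $(J,\Theta)$ is not a hyper-elliptic Jacobian, then either $Z$ is empty, or $g\ge4$ and $Z$ is one reduced point.
\end{cor}

\begin{pf}[Proof of Theorem \ref{T2}]
By Proposition \ref{P1} the dimension in question is $h^0(I_1(2\Theta))$. If $g\le2$, then $(J,\Theta)$ is a hyper-elliptic Jacobian, $\Theta$ is smooth, and $2^g=1+\frac12g(g+1)$. A hyper-elliptic Jacobian with $g\ge3$ has $\dim\Sing\Theta=g-3$, so $e=2$ by (c), and (\ref{h0}) applies.

In all other cases Corollary \ref{C1} and (\ref{h0}) give either $2^g$ with $g\ge3$, or $2^g-1$ with $g\ge4$. Both exceed $1+\frac12g(g+1)$. The statement on the cokernel follows from Proposition \ref{P1}(2).
\end{pf}

\begin{pf}[Proof of Theorem \ref{T1}]
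By Lemma \ref{L1} we may assume that $D=\Theta$ is a principal polarization. Write $(J,\Theta)$ as a product of factors $(J_i,\Theta_i)$ of dimension $g_i$ with $\Theta_i$ irreducible. The varieties $J_i-\Theta_i$ are affine, so
$$
H^g(J-\Theta)=\textstyle\bigotimes_iH^{g_i}(J_i-\Theta_i).
$$
The factors are non-zero by Proposition \ref{P1}, and $\mathrm{Im}(r)$ is the tensor product of the images of the restrictions $r_i$. Hence $r$ is surjective if and only if every $r_i$ is. For a hyper-elliptic factor the map (\ref{W}) is bijective by \cite[Proposition 5]{NS} and \cite{N}. For any other factor it is not surjective, by Theorem \ref{T2}.

It remains to see that (\ref{W}) is not injective for a non-trivial polarized product $J_1\times J_2$. Let $\omega_i$ be the class of $\Theta_i$, and take non-zero primitive classes $\eta_i\in H^{g_i-1}(J_i)$. Since $\omega_i^2\eta_i=0$, the non-zero class $(\omega_1-\omega_2)\eta_1\eta_2\in H^g(J)$ is primitive. So it is non-zero in $W^g$, while it vanishes on $J-\Theta$.
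\end{pf}

Theorem \ref{T1} limits the range of the description of observables proposed in \cite[Appendix F]{NS}. It also gives a topological criterion.

\begin{cor}
{\rm(1)} Suppose that the affine ring of $J-\Theta$ is generated over $\C[\partial_1,\dots,\partial_g]$ by $1$ and the minors of the matrix $(\partial_i\partial_j\log\theta)$. Then $(J,\Theta)$ is a product of hyper-elliptic Jacobians.

\noindent{\rm(2)} Let $D$ be reduced and ample. If $J-D$ is homotopy equivalent to an affine hyper-elliptic Jacobian of dimension $g$, then $(J,D)$ is a hyper-elliptic Jacobian with its theta divisor.
\end{cor}
\begin{pf}
(1) A minor multiplied by $dx_1\wedge\cdots\wedge dx_g$ is, up to sign, a product of the forms $dx_i$ and $d(\partial_j\log\theta)$. The functions $\partial_j\log\theta$ change by constants under the period lattice, so the classes of all these forms come from $H^1(J)$. Hence $r$ is surjective.

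(2) The injection $H^1(J)\to H^1(J-D)$ is bijective by dimension, and $H^g(J-D)$ is spanned by products of classes of degree one. So $r$ is surjective and $D$ is principal. Then (\ref{W}) is bijective by dimension.
\end{pf}

We turn to the minimal exponent. A reduced divisor has rational singularities if and only if $\ta>1$ \cite{Sa}. Its ideal $I_1$ is trivial if and only if $\ta\ge2$ \cite{MP2}. The next result is proved in Appendix B. The singularity is not assumed to be isolated.

\begin{prop}\label{P5}
Let $D$ be a reduced divisor with rational singularities on a smooth variety $X$ of dimension $n\ge3$. If $I_1$ is the maximal ideal of a point, then $\ta(D)\ge2n/(n+1)$.
\end{prop}

\begin{pf}[Proof of Theorem \ref{T3}]
Apply Corollary \ref{C1}. Outside $Z$ the minimal exponent is at least $2$. If $Z$ is a point, then $g\ge4$, and Proposition \ref{P5} gives $\ta(\Theta)\ge2g/(g+1)>3/2$. For hyper-elliptic Jacobians the value is $\infty$ if $g\le2$, and $3/2$ if $g\ge3$ by \cite{SY}.
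\end{pf}

\section{Appendix A. Proof of Proposition \ref{P2}.}

The first two steps follow \cite{MeP,HJ}, and the third follows \cite{PP,Sch}. We use Schreieder's theorem \cite[Theorem 1]{Sch}, which applies because $\Theta$ has rational singularities and is trivial for $d=0$:
\begin{description}
\item[(d)] Let $Z_1+V_1=\Theta$ for subvarieties of dimensions $d$ and $g-1-d$. Then no non-zero holomorphic $d$-form on $J$ vanishes on $Z_1$, and $Z_1\times V_1\to\Theta$ has degree at least $\binom{g-1}{d}$.
\end{description}
Applied to decomposable forms, (d) says that every subspace of $T$ of codimension $d$ is complementary to some tangent space of $Z_1$. Hence, for every subvariety $S\subset J$,
\begin{equation}
\dim(Z_1+S)=\min(g,\ d+\dim S).\label{nd}
\end{equation}
Let $\sigma,p_1,p_2:J\times J\to J$ be the addition and the projections, and let $L=\O(\Theta)$.

\medskip\noindent{\it Step 1.}
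Let $M$ be the translate of $L$ whose section is $\theta(x+a)$, and put $\mathcal{F}=I_1\otimes M$. We show that $H^*(\mathcal{F})=0$ for $a\notin V$.

The exchange of factors acts trivially on the vector bundle $\sigma_*(M\boxtimes M)$, because all second order theta functions are even. So its subsheaves $\sigma_*(\mathcal{F}\boxtimes M)$ and $\sigma_*(M\boxtimes\mathcal{F})$ coincide. It follows that the map
$$
\sigma_*(\mathcal{F}\boxtimes M)\to\sigma_*(\mathcal{F}\boxtimes M|_Z)\subset\sigma_*(M\boxtimes M|_Z)
$$
is zero. By (b), $R^i\sigma_*(\mathcal{F}\boxtimes M)=0$ for $i>0$. The Leray spectral sequence and the K\"unneth formula now show that
$$
H^*(\mathcal{F})\otimes H^0(M)\to H^*(\mathcal{F})\otimes H^0(M|_Z)
$$
is zero. For $a\notin V$ this map is injective, which proves the claim.

\medskip\noindent{\it Step 2.}
By Step 1 the complex $\mathcal{K}=Rp_{2*}(p_1^*I_1\otimes\sigma^*L)$ has support $V$. The complex $\mathcal{K}\otimes L^{-1}$ is the Fourier--Mukai transform of $I_1\otimes L$. On cohomology this transform is bijective, sends classes of dimension $k$ to classes of dimension $g-k$, and sends $w_k$ to $(-1)^kw_{g-k}$ \cite[Ch.~16]{BL}.

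For $k>d$ the component of dimension $k$ of $\ch(I_1\otimes L)$ is $w_k$. Taking $k=d+1$, we see that $w_e$ is a rational combination of classes of $e$-dimensional subvarieties of $V$. Let $Z_1$ be any $d$-dimensional component of $Z_{\rm red}$. Then $[Z_1]*w_e\ne0$, since $w_e$ is proportional to the class of a general complete intersection. So $Z_1+V_1=\Theta$ for some $V_1\subset V$ of dimension $e$. Now (\ref{nd}) and $Z_1+V\subset\Theta$ give $\dim V=e$.

Consequently $\ch(\mathcal{K}\otimes L^{-1})$ has no component of dimension greater than $e$, and $\ch(I_1\otimes L)$ has none of dimension at most $d$. We obtain
$$
\ch(\O_Z\otimes L)=w_0+\cdots+w_d,\qquad \ch(\mathcal{K}^\vee\otimes L)=w_0+\cdots+w_e,
$$
where $\mathcal{K}^\vee$ is the derived dual.

\medskip\noindent{\it Step 3.}
In the triangle $\mathcal{K}\to\O_J\to Rp_{2*}(p_1^*\O_Z\otimes\sigma^*L)$, the last term is locally a complex of free modules in degrees $0,\dots,d$. So $\mathcal{K}^\vee$ is locally a complex of free modules
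$$
0\to\mathcal{E}_{d+1}\to\cdots\to\mathcal{E}_1\to\O_J .
$$
It is exact outside $V$, which has codimension $d+1$. By the acyclicity lemma it resolves $\O_{V'}$, where $V'$ is a Cohen--Macaulay scheme of pure dimension $e$ with support $V$. In particular $\mathcal{K}$ is a sheaf placed in degree $d+1$.

By Fourier inversion, the derived fibres of $I_1$ lie in degrees at least $d+1-g=-e$. Thus $\O_Z$ has projective dimension at most $e+1=g-d$, and all associated points of $Z$ have dimension $d$.

Write the cycles of $Z$ and $V'$ as $\sum m_iZ_i$ and $\sum n_jV_j$. By (\ref{nd}) each $Z_i+V_j$ equals $\Theta$. The identity $w_d*w_e=\binom{g-1}{d}\omega$ becomes
$$
\sum_{i,j}m_in_j\deg(Z_i\times V_j\to\Theta)=\binom{g-1}{d}.
$$
By (d) there is only one term, and $m_1=n_1=1$. Hence $Z$ and $V'$ are reduced and irreducible, and $V'=V$. QED.

\section{Appendix B. Proof of Proposition \ref{P5}.}

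We have $1<\ta<2$. Shrink $X$ to an affine neighbourhood of the given point such that $D=\{f=0\}$, $df\ne0$ outside $D$, and there are \'etale coordinates $x_1,\dots,x_n$ generating the ideal $\mathfrak{m}=I_1$. We locate the poles of the integral
$$
\zeta(\gamma,s)=\int_X\phi\,\|x\|^{2s}|f|^{-2\gamma},\qquad \phi\in C_c^\infty(X),
$$
in two ways. Integrals and divergences refer to the Euclidean volume in the coordinates $x$.

Let $\pi:Y\to X$ be a log resolution of $D$ and $\mathfrak{m}$ which is an isomorphism outside $\Sing D$. Let $E=\sum E_i$ be the reduced preimage of $D$, and write
$$
\pi^*D=\sum N_iE_i,\qquad K_{Y/X}+E=\sum A_iE_i,\qquad \mathfrak{m}\O_Y=\O(-G),\quad G=\sum m_iE_i .
$$
The log canonical threshold of $\mathfrak{m}$ is $n$, so $A_i\ge nm_i$. The divisor
$$
B=\sum(A_i-N_i)E_i=K_{Y/X}-\lfloor(1-\epsilon)\pi^*D\rfloor
$$
is exceptional. It is effective because $(X,D)$ is log canonical. With the local vanishing theorem \cite[9.4]{La} we get
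\begin{equation}
H^0(Y,\O(B))=\O(X),\qquad H^1(Y,\O(B))=H^1(Y,\O(B-G))=0 .\label{van}
\end{equation}

Put $\mathcal{T}=T_Y(-\log E)\subset\pi^*T_X$ and $\mathcal{N}=\pi^*T_X/\mathcal{T}$. By the construction of the Hodge ideals in \cite{MP} and Saito's strictness theorem, $\Omega^n_X\otimes F_1/F_0$ is the zeroth direct image of the complex
$$
\Omega_Y^{n-1}(\log E)\to\Omega_Y^n(E)\otimes\pi^*T_X ,
$$
placed in degrees $-1,0$. This complex is the inclusion $\mathcal{T}\subset\pi^*T_X$ tensored with $\Omega^n_Y(E)$. Since $I_0=\O$, we obtain an $\O(X)$-linear isomorphism
\begin{equation}
H^0(Y,\mathcal{N}(B))\simeq\mathfrak{m}/(f).\label{N}
\end{equation}
On the smooth part of $D$ it sends a vector field $v$ to $v(f)$.

For an ordinary double point $\ta=n/2\ge2n/(n+1)$. We assume from now on that the given point is not of this type.

\medskip\noindent{\bf Lemma B1.} {\it For each $h\in\mathfrak{m}$ there are a finite open cover $\{Y_a\}$ of $Y$ and rational vector fields $v_a$ such that, on $Y_a\cap Y_b$ and on $Y_a$ respectively,}
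$$
v_a-v_b\in\mathcal{T}(B);\qquad v_a(f)=h,\quad v_a(x_j)\in\O(B-G),\quad \dv v_a\in\O(B).
$$
\begin{pf}
Lift the section given by (\ref{N}) locally to $v_a\in\pi^*T_X(B)$. The first condition holds. The functions $v_a(f)-h$ glue to a section of $\O(B)/f\O(B)$. By (\ref{van}) this is an element of $\O(X)/(f)$. It vanishes on the smooth part of $D$, so it is zero. The map $\mathcal{T}\to\O_Y$, $u\mapsto u(f)/f$, is surjective. We can therefore correct $v_a$ by a local section of $\mathcal{T}(B)$ so that $v_a(f)=h$.

Logarithmic fields preserve $\O(-G)$. So the functions $v_a(x_j)$ glue to an element of $Q=H^0(\O(B)/\O(B-G))$, which does not depend on the lifts. By (\ref{van}), $Q$ is a quotient of $\O(X)/\mathfrak{m}=\C$. As $h$ varies we get an $\O(X)$-linear map $\mathfrak{m}\to Q^n$ which sends $\partial_jf$ to the $j$-th unit vector. If $Q\ne0$, the $\partial_jf$ are independent in $\mathfrak{m}/\mathfrak{m}^2$, and the point is an ordinary double point. Hence $Q=0$ and $v_a(x_j)\in\O(B-G)$.

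Finally, the divergence of a section of $\mathcal{T}(B)$ lies in $\O(B)$, because $B$ and $K_{Y/X}$ are supported on $E$. By (\ref{van}) there are $b_a\in\O(B)$ such that the functions $\dv v_a-b_a$ glue. The resulting function is regular on $X-\Sing D$, hence on $X$. Since $B\ge0$, we get $\dv v_a\in\O(B)$.
\end{pf}

\noindent{\bf Lemma B2.} {\it The function $(1-\gamma)^2\zeta(\gamma,s)$ continues holomorphically to the domain}
\begin{equation}
\mathrm{Re}\,\big((2-\gamma)N_i+(s-1)m_i\big)>0\quad\text{\it for all } i.\label{dom}
\end{equation}
\begin{pf}
Fix $h\in\mathfrak{m}$ and a smooth partition of unity $\rho_a$ on $Y$ for the cover of Lemma B1. On $X-D$ put
$$
v=\sum_a\rho_av_a=\sum_jv^j\partial_j,\qquad \delta=\dv v,\qquad \kappa=\sum_{j,k}\bar\partial_kv^j\,\partial_j\bar v^k .
$$
Then $v(f)=h$. Near a point of $Y_b$ let $y_i$ be local equations of the $E_i$, and put $\beta=\prod|y_i|^{N_i-A_i}$. We claim that
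\begin{equation}
v^j=O(\beta\|x\|),\qquad\delta=O(\beta),\qquad\kappa=O(\beta^2).\label{est}
\end{equation}
The first bound is immediate from Lemma B1. The others follow from
$$
\delta=\sum_a\rho_a\dv v_a+\sum_a(v_a-v_b)(\rho_a),\qquad \bar\partial v=\sum_a\bar\partial\rho_a\otimes(v_a-v_b).
$$
Here $\kappa$ is the trace of the composition of the tensor $\bar\partial v$ with its conjugate, so it may be estimated in coordinates on $Y$.

Let $\psi=\phi\|x\|^{2s-2}$. For bounded $s$ and $\mathrm{Re}\,\gamma\ll0$ the function $\Phi=|f|^{2-2\gamma}$ vanishes to high order along $E$, and we may integrate by parts. Since $v\bar v\Phi=(1-\gamma)^2|h|^2|f|^{-2\gamma}$, we get
$$
(1-\gamma)^2\int\psi|h|^2|f|^{-2\gamma}=\int\Phi\,(\bar v+\bar\delta)(v\psi+\delta\psi).
$$
Consider the field $u=\sum_j\bar v(v^j)\partial_j$. It satisfies $u(f)=\bar v(h)=0$ and $\dv u=\bar v(\delta)+\kappa$. In particular $u(\Phi)=0$, so $\int\Phi\,(u\psi+\psi\,\dv u)=0$. Subtracting this integral gives
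$$
(1-\gamma)^2\int\psi|h|^2|f|^{-2\gamma}
=\int\Phi\Big(\sum_{j,k}v^j\bar v^k\partial_j\bar\partial_k\psi+\bar\delta\,v\psi+\delta\,\bar v\psi+(|\delta|^2-\kappa)\psi\Big).
$$
By (\ref{est}) the bracket is $O(\beta^2\|x\|^{2\mathrm{Re}\,s-2})$. The volume form contributes $\prod|y_i|^{2A_i-2}$. On $Y$ the last integrand is thus bounded by a constant times
$$
\prod_i|y_i|^{\,2\mathrm{Re}((2-\gamma)N_i+(s-1)m_i)-2}.
$$
The integral converges locally uniformly in the domain (\ref{dom}). Summing over $h=x_1,\dots,x_n$ proves the lemma.
\end{pf}

Davis, L\H orincz and Yang \cite{DLY} proved that $-\ta$ is the largest non-trivial pole of the distribution $|f|^{2t}$, the trivial ones being the simple poles at negative integers. So we can choose $\phi$ such that $\zeta(\gamma,0)$ has a pole at $\gamma=\ta$.

Locally on $Y$, both $|f|^2$ and $\|x\|^2$ are monomials in the $|y_i|^2$ times positive smooth functions. Hence $\zeta$ is meromorphic on $\C^2$, and its polar set is a union of lines of the form
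$$
\gamma N_i=A_i+sm_i+k,\qquad k=0,1,2,\dots
$$
One of the polar lines passes through $(\ta,0)$. For this line $\ta N_i\ge A_i\ge nm_i$. It also passes through the point $(\ta+m_i/N_i,\,1)$, whose first coordinate exceeds $1$. By Lemma B2, $\zeta$ is holomorphic near $(\gamma,1)$ for $1<\gamma<2$. Therefore
$$
2\le\ta+\frac{m_i}{N_i}\le\ta\Big(1+\frac1n\Big),
$$
which proves Proposition \ref{P5}. QED.

\end{document}
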